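# A proof of the TS/ST correspondence on $Y^{N,0}$ geometries at generic $\hbar$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spectral determinant of the quantum mirror curve of the $Y^{N,0}$ geometry is the sum, over the root lattice, of the exponentiated topological string grand potential. The result holds for every $N\ge2$, almost every $\hbar>0$ and sufficiently large mass parameter. This is the conjectural five dimensional identity behind the matrix models for the magnetic phase of $SU(N)$ $\mathcal N=2$ Yang–Mills theory. We also obtain the normalization in closed form, and an exact change of frame for the five dimensional matrix model.

## 1 Introduction

The topological string/spectral theory (TS/ST) correspondence [2,3] attaches trace class operators to a toric Calabi–Yau threefold by quantizing its mirror curve. It predicts their Fredholm determinant in terms of two limits of the refined topological string: the Gopakumar–Vafa (GV) limit and the Nekrasov–Shatashvili (NS) limit.

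Bonelli, Grassi and Tanzini [1] applied this proposal to the $Y^{N,0}$ geometries, which engineer pure $SU(N)$ gauge theory. They wrote the Taylor coefficients of the determinant as an $(N-1)$-cut matrix model. Assuming the correspondence, and taking a dual four dimensional limit in which $\hbar\to\infty$, they identified the limiting determinant with the Nekrasov–Okounkov partition function. For $N=2$ this identification had been proved in [4]. For general $N$ it was later derived by Gavrylenko, Grassi and Hao [5], assuming the Kyiv formula. In the opposite limit $\hbar\to0$, the predicted quantization conditions were recently proved in [6].

At finite $\hbar$ the trace class property is known [7,8,9], and there are partial results at $\hbar=2\pi$ [10]. The five dimensional identity itself is posed as an open problem in [5] and is still treated as a conjecture in [6,11]. To our knowledge it has not been proved for any $N$, including $N=2$, which is local $\mathbb P^1\times\mathbb P^1$.

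In this paper we prove it for all $N\ge2$. We show that
$$
\det\Big(1+\sum_{j=1}^{N-1}\kappa_j\mathrm A_j^{\rm 5D}\Big)=\sum_{w\in\mathbb Z^N,\ \sum w_i=0}e^{J(a+2\pi\mathrm i w)}\tag{1.1}
$$
whenever $\hbar/2\pi$ is Diophantine and the mass parameter $\xi$ is large enough. Here $J$ is the full grand potential and $a$ denotes the quantum Kähler parameters. We do not use a Kyiv formula or a $q$-Toda equation. Rational and Liouville values of $\hbar/2\pi$ are not covered.

Section 2 reviews the conjecture and states the result. In section 3 we construct two solutions of the difference equation from the NS free energy. For real $\hbar$ they have dense sets of poles. In section 4 we cancel these poles by solving a linear system, whose determinant turns out to be the GV part of (1.1). In section 5 we build the resolvent from the resulting entire solutions and compute its trace. Section 6 returns to the matrix model of [1].

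Several ingredients come from earlier work. The nonlinear equation of section 3 is that of [12], related to Baxter solutions in [13] and, for the $q$-Toda chain, in [14]. The linear system of section 4 is a discrete Riemann–Hilbert problem in the sense of [15], and the identification of Cauchy minors with Nekrasov terms follows [16]. The form of the resolvent kernel is modelled on [17]. Entire off-shell solutions were proposed conjecturally in [11]. The appendix adapts the Mayer expansion of [18].

## 2 Reviewing the conjecture

Throughout we write
$$
\operatorname{sh}x=2\sinh\tfrac x2,\qquad \operatorname{ch}x=2\cosh\tfrac x2,\qquad \operatorname{ct}x=\tfrac12\coth\tfrac x2,\qquad \sigma(x)=2\sinh\tfrac{\pi x}{\hbar},
$$
$$
\epsilon=\mathrm i\hbar,\qquad g_s=\frac{4\pi^2}{\hbar},\qquad t=\log\xi,\qquad z=\lambda^2=e^{-t},\qquad \tilde z=e^{-2\pi t/\hbar},
$$
with $\lambda>0$. Shifts are denoted by $h^{[n]}(x)=h(x+n\epsilon/2)$ and $h^\pm=h^{[\pm1]}$. A bar is a label and never means complex conjugation. The symbol $\mathrm{p.v.}\!\int$ is the average of the integrals along $\mathbb R\pm\mathrm i0$.

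### 2.1 Operator theory

Let $[\mathsf x,\mathsf p]=\mathrm i\hbar$, and let $\mathcal D$ be the span of the Gaussians $e^{-\alpha x^2+\beta x}$ with $\operatorname{Re}\alpha>0$. The operator
$$
\rho^{-1}=e^{\mathsf p}+e^{-\mathsf p-(N-2)\mathsf x}+e^{\mathsf x}+\xi e^{-(N-1)\mathsf x}
$$
is defined by its Friedrichs extension from $\mathcal D$. In symmetric ordering, the determinant in (1.1) is
$$
\Xi=\det\Big(1+\sum_j\kappa_j\,\rho^{1/2}e^{-(j-1)\mathsf x}\rho^{1/2}\Big)=\sum_{M_j\ge0}Z_N(M)\prod_j\kappa_j^{M_j}.\tag{2.1}
$$
The coefficients $Z_N(M)$ are the fermionic traces written as a matrix model in section 3 of [1].

This is the determinant of one quadratic form relative to another, so it is unchanged when the same bijection of $\mathcal D$ is applied to both. We multiply on both sides by $e^{(N-2)\mathsf x/4}$, shear $\mathsf p$, translate $\mathsf x$ by $t/N$ and divide by $\xi^{1/2}$. Then $\Xi$ is the determinant of
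$$
\mathrm O=\lambda(e^{\mathsf p}+e^{-\mathsf p})+W(\mathsf x),\qquad W(x)=\operatorname{ch}(Nx)+\sum_{j=1}^{N-1}H_je^{(N/2-j)x},\qquad H_j=\kappa_j\xi^{-j/N},\tag{2.2}
$$
relative to its value $\mathrm O_0$ at $H=0$.

The form domain is $\mathcal F=\{u: e^{\pm N\mathsf x/4}u,\ e^{\pm\mathsf p/2}u\in L^2\}$. Indeed, multiplication by wide Gaussians and convolution with narrow ones converge strongly to the identity on $\mathcal F$, so $\mathcal D$ is dense in it.

### 2.2 The grand potential

Let $\sum_{i=1}^Na_i=0$ and $a_{ij}=a_i-a_j$. The five dimensional Nekrasov function is the sum over $N$-tuples of Young diagrams
$$
Z(a,z;\epsilon_1,\epsilon_2)=\sum_{Y}z^{|Y|}\prod_{i,j}\prod_{s\in Y_i}\frac1{\operatorname{sh}\omega_{ij}(s)\,\operatorname{sh}(\epsilon_1+\epsilon_2-\omega_{ij}(s))},\tag{2.3}
$$
where $\omega_{ij}(s)=a_{ij}-\epsilon_1\,\mathrm{leg}_{Y_j}(s)+\epsilon_2(\mathrm{arm}_{Y_i}(s)+1)$. Its NS limit, taken order by order in $z$, is
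$$
\mathcal W=\lim_{\epsilon_2\to0}\epsilon_2\log Z(a,z;\epsilon,\epsilon_2).
$$

Set $E=\sum_ia_i\partial_{a_i}+\hbar\partial_\hbar$ and $\mathcal E=E+t\partial_t$. The grand potential of [2,3], expressed through Nekrasov functions as in [5], is
$$
J=A_N(t,\hbar)+J_0+\log Z\Big(\frac{2\pi a}{\hbar},(-1)^N\tilde z;\mathrm ig_s,-\mathrm ig_s\Big),\tag{2.4}
$$
$$
J_0=\frac{t}{4\pi\hbar}\sum_ia_i^2+\sum_{i<j}f_\hbar(a_{ij})+\frac{\mathrm i}{2\pi}(\mathcal E-1)\mathcal W.\tag{2.5}
$$
The function $f_\hbar$ collects the remaining polynomial terms and the one-loop NS and GV terms:
$$
f_\hbar(a)=\frac{a^3}{12\pi\hbar}+\Big(\frac{\pi}{6\hbar}-\frac{\hbar}{24\pi}\Big)a-\frac{\mathcal E-1}{2\pi}\sum_{n\ge1}\frac{\cot(n\hbar/2)}{n^2}e^{-na}-\sum_{n\ge1}\frac{e^{-2\pi na/\hbar}}{2n\sin^2(ng_s/2)}.
$$
These terms are the residues at $k=0$, $k=\mathrm in$ and $k=2\pi\mathrm in/\hbar$ of
$$
f_\hbar(a)=\frac14\,\mathrm{p.v.}\!\int\frac{\coth(\hbar k/2)}{k\sinh^2\pi k}\,e^{\mathrm ika}\,dk.\tag{2.6}
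$$
This integral continues $f_\hbar$ to an even function on $|\operatorname{Im}a|<2\pi$.

The Kähler parameters range over
$$
\mathcal T=\{a\in\mathbb C^N:\ \textstyle\sum a_i=0,\ \operatorname{Re}a_1>\dots>\operatorname{Re}a_N\}.
$$
They are related to the $H_j$ by the quantum mirror map [19]. Put $P(x)=\prod_i\operatorname{ch}(x-a_i)$ and solve $\mathcal Y+z/\mathcal Y^{[2]}=W$ as a series in $z$. The mirror map is
$$
\int_{x_0}^{x_0+2\pi\mathrm i}\log\frac{\mathcal Y}{P}\,dx=0,\qquad \operatorname{Re}a_{j+1}<x_0<\operatorname{Re}a_j,\quad j=1,\dots,N-1.\tag{2.7}
$$
It determines $H_j(a)$ as a series in $z$, whose first term is the $j$-th elementary symmetric function of the $e^{a_i}$.

### 2.3 The result

We call $\hbar/2\pi$ Diophantine if there are $c,\gamma>0$ such that $|n\hbar-2\pi m|\ge c|n|^{-\gamma}$ for all integers $m$ and $n\neq0$. Almost every $\hbar$ has this property.

**Theorem.** *Let $N\ge2$ and let $\hbar/2\pi$ be Diophantine. For each compact subset of $\mathcal T$ there is $t_0$ such that the following holds on it for $t>t_0$. The series for $H_j(a)$ and $J_0$ converge, and*
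$$
\Xi(H(a))=\sum_{w\in\mathbb Z^N,\ \sum w_i=0}e^{J(a+2\pi\mathrm iw)}.\tag{2.8}
$$
*The combined sum over $w$ and Young diagrams converges absolutely and uniformly. The normalization is*
$$
A_N=\frac{\pi(N^2-1)t}{12N\hbar}+\frac{Nf_\hbar(0)-f_{N\hbar}(0)}2+\frac18\int_{\mathbb R+\mathrm i0}\frac{e^{\mathrm ikt}\,dk}{k\sinh^2(\pi k)\sinh(N\hbar k/2)}.\tag{2.9}
$$

Sections 3–5 and the appendix contain the proof. Below, $\delta$ is a derivative in $a$ along a constant direction with $\sum\delta a_i=0$, at fixed $x,t,\hbar$.

## 3 The Nekrasov–Shatashvili phase

### 3.1 Small denominators

Let $a_j^\circ=\pi\mathrm i(N+1-2j)/N$. At this point $P=\operatorname{ch}(Nx)$. Enlarge the given compact set so that it has interior, and let $\mathcal A$ be its convex hull with $a^\circ$.

On $\mathcal A$ we have $|\operatorname{Im}(a_{ij}-a_{ij}^\circ)|\le C|\operatorname{Re}a_{ij}|$. Hence
$$
|a_{ij}+\mathrm iy|\ge (1+C)^{-1}|a^\circ_{ij}+\mathrm iy|\qquad\text{for all real }y,
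$$
so it suffices to bound small denominators at $a^\circ$. All estimates below are uniform on $\mathcal A$.

For $p=(i,r)$ with $r\in\mathbb Z+\frac12$, put $x_p=a_i+2\pi\mathrm ir$. We abbreviate $x_i=a_i+\mathrm i\pi$. Every pole we meet lies in
$$
\Lambda=\{x_p+n\epsilon/2:\ n\in\mathbb Z\}.
$$
By the Diophantine condition, points of $\Lambda$ with distinct labels are separated by at least an inverse power of those labels. We also have, for some $c>0$,
$$
\prod_{k=1}^n|P(x_i\pm k\epsilon)|\ge c^n,\qquad \prod_{k=1}^n\prod_j|\sigma(a_{ij}\pm2\pi\mathrm ik)|\ge c^n.\tag{3.1}
$$
Indeed, at $a^\circ$ both are products of consecutive factors $|1-q^l|$, with $q=e^{\mathrm iN\hbar}$ and $q=e^{\mathrm ig_s/N}$ respectively. The bound then follows from Euler's identity
$$
\sum_{n\ge0}\frac{u^n}{(q;q)_n}=\exp\sum_{n\ge1}\frac{u^n}{n(1-q^n)},
$$
whose right side converges for $|u|<1$.

The set $\Lambda$ is dense in the lines $\operatorname{Re}x=\operatorname{Re}a_i$, so we need a substitute for meromorphic functions. Call a function *tame* if, on each bounded rectangle, it is a holomorphic function plus a sum of principal parts of bounded order at points of $\Lambda$, with coefficients decreasing faster than any power of $|r|+|n|$.

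Such a sum converges off the vertical lines. By Borel–Cantelli, almost every horizontal line stays at distance at least $c(|r|+|n|)^{-3}$ from each point of $\Lambda$. We call these lines *good*, and the sum converges uniformly on them.

Re-expanding a principal part around another point of $\Lambda$ costs only a power of the labels. This has three consequences.

- By partial fractions, tame functions form an algebra closed under differentiation.
- A tame function has a formal Laurent series at each point of $\Lambda$, which is its asymptotic expansion in the horizontal direction. Values, residues and regularity refer to this series.
- The residue theorem holds, by termwise integration, for rectangles with good horizontal sides. A tame function with no principal parts is entire.

The derivative $\delta$ will act termwise on our series and preserves tameness.

### 3.2 The nonlinear equation

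Let
$$
\Sigma=\{x_i-(n+\tfrac12)\epsilon\}_{i,\,n\ge0},\qquad \bar\Sigma=\{x_i+(n+\tfrac12)\epsilon\}_{i,\,n\ge0}.
$$
We look for series $\ell,\bar\ell=O(z)$ whose coefficients are rational in $e^x$, have poles only in $\Sigma$ and $\bar\Sigma$ respectively (modulo $2\pi\mathrm i$), and take opposite finite values at $x=\pm\infty$. With $v=e^\ell$ and $\bar v=e^{\bar\ell}$, we require
$$
v\bar v=1+U,\qquad U=U_0\,v^{[2]}\bar v^{[-2]},\qquad U_0=\frac z{P^+P^-}.\tag{3.2}
$$
Splitting $\log(1+U)$ into principal parts gives a unique solution, order by order. The appendix shows that
$$
z\partial_z\mathcal W=2\ell_\infty,\qquad \delta\mathcal W=-\sum_i\delta a_i\log C_i,\qquad C_i=\frac{v(x_i+\epsilon/2)}{\bar v(x_i-\epsilon/2)},\tag{3.3}
$$
where $\ell_\infty=\ell(+\infty)$.

We now prove convergence. By induction on $n$, equation (3.2) shows that $v$ has at most a simple pole at $y_{i,n}=x_i-(n+\frac12)\epsilon$. Its residue $b_{i,n}$ satisfies a first order recursion in $n$, whose solution is
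$$
b_{i,n}=\frac{z^{n+1}\,C_i\,\bar v(y_{i,n+1})}{P'(x_i)\,P(x_i-(n+1)\epsilon)\prod_{k=1}^nP(x_i-k\epsilon)^2}.\tag{3.4}
$$
The normalization at infinity gives
$$
v=\sqrt{1+\tfrac14\big(\textstyle\sum b_{i,n}\big)^2}+\sum b_{i,n}\operatorname{ct}(x-y_{i,n}).
$$
The same formulae hold for the residues $\bar b$ of $\bar v$, with $\epsilon\to-\epsilon$ and $v\leftrightarrow\bar v$.

This is a fixed point equation for $(b,\bar b)$, which we consider in the norm $\sup2^n(|b_{i,n}|+|\bar b_{i,n}|)$. By section 3.1, the right side is holomorphic on a small ball and has norm $O(z)$. For small $z$ it is therefore a contraction. The fixed point is holomorphic in $z$, continuous on $\mathcal A$ and holomorphic in its interior. Its Taylor series is the unique formal solution. Thus $v$ and $\bar v$ are tame, and $\mathcal W$ converges.

Differentiating the formal equation in $\hbar$ gives a linear equation with the same invertible linearization. Its source contains only additional powers of the labels. Hence $\partial_\hbar\mathcal W$ converges too.

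### 3.3 The Baxter equation

Define
$$
W=\frac{Pv^-+zv^{[3]}/P^{[2]}}{v^+}=\frac{P\bar v^++z\bar v^{[-3]}/P^{[-2]}}{\bar v^-}.\tag{3.5}
$$
The two expressions agree, since by (3.2) both become $P(1+U^++U^-)$ when multiplied by $v^+\bar v^-$.

Order by order, the first can have poles only at $x_i-n\epsilon$ and the second only at $x_i+n\epsilon$, with $n\ge1$. So $W$ is entire. Since $W/P\to1$ at $\pm\infty$, it has the form (2.2). Moreover $\mathcal Y=Pv^-/v^+$ solves $\mathcal Y+z/\mathcal Y^{[2]}=W$ and satisfies (2.7). The coefficients of $W$ are therefore the mirror map $H_j(a)$, which converges.

Introduce the double sine function
$$
\log s(x)=-\frac14\,\mathrm{p.v.}\!\int\frac{e^{\mathrm ikx}\,dk}{k\sinh(\pi k)\sinh(\hbar k/2)},\qquad S=s^+s^-.
$$
It is meromorphic, with simple poles at $2\pi\mathrm ir+(n+\frac12)\epsilon$ for half-integer $r>0$ and $n\ge0$, and with zeros at the opposite points. The integral gives
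$$
\frac{s^-}{s^+}=\operatorname{ch}x,\qquad S(x)S(-x)=1,\qquad \frac{S(x-\mathrm i\pi)}{S(x+\mathrm i\pi)}=\sigma(x)^2,\qquad e^{f_\hbar(x+\mathrm i\pi)-f_\hbar(x-\mathrm i\pi)}=S(x).\tag{3.6}
$$
As $\operatorname{Re}x\to\pm\infty$ we have $\log s=\pm\frac{\mathrm i}{4\hbar}(x^2+\text{const})$, up to exponentially small terms.

Set $g=\prod_is(x-a_i)$, so that $g^-/g^+=P$, and define
$$
Q=\lambda^{x/\epsilon}g^+v^+,\qquad \bar Q=\lambda^{-x/\epsilon}\,\bar v^-/g^-.
$$
By (3.5) and (3.2), these tame functions solve the Baxter equation with unit Casoratian:
$$
\lambda(Q^{[2]}+Q^{[-2]})=WQ,\qquad \{Q,\bar Q\}:=\lambda(Q\bar Q^{[2]}-Q^{[2]}\bar Q)=1.\tag{3.7}
$$
For large $|\operatorname{Re}x|$ in any horizontal strip,
$$
|Q|\le Ce^{-\frac N{2\hbar}|\operatorname{Re}x|(\frac\hbar2+\operatorname{Im}x)},\qquad |\bar Q|\le Ce^{-\frac N{2\hbar}|\operatorname{Re}x|(\frac\hbar2-\operatorname{Im}x)}.\tag{3.8}
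$$

Let $\Pi_\pm$ be the sets of labels $p=(i,r)$ with $e_p:=\operatorname{sgn}r=\pm1$. The zeros of $g^+$ cancel the poles of $v^+$ with $r<0$. So $Q$ has only simple poles, at $x_p+\epsilon\mathbb Z$ with $p\in\Pi_+$. Likewise $\bar Q$ has only simple poles, at $x_p+\epsilon\mathbb Z$ with $p\in\Pi_-$.

For $p\in\Pi_+$, the residues of $Q$ and the values of $\bar Q$ along $x_p+\epsilon\mathbb Z$ solve the same recursion. Their Casoratian is the residue of a constant, so they are proportional. Thus, for all $n\in\mathbb Z$,
$$
\operatorname*{Res}_{x_p+n\epsilon}Q=c_p\,\bar Q(x_p+n\epsilon)\quad(p\in\Pi_+),\qquad \operatorname*{Res}_{x_p+n\epsilon}\bar Q=c_p\,Q(x_p+n\epsilon)\quad(p\in\Pi_-).\tag{3.9}
$$
Taking $n=0$ gives
$$
c_p=\operatorname*{Res}_{x_p}\,(C_i\mathcal S)^{e_p},\qquad \mathcal S(x)=e^{\mathrm itx/\hbar}\prod_jS(x-a_j).\tag{3.10}
$$
From (3.6) and (3.1) we get $|c_p|\le C^{|r|}\exp(-t\,e_p\operatorname{Im}x_p/\hbar)$.

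## 4 The self-dual phase

### 4.1 Entire solutions

Put
$$
\zeta(x)=\frac{2\pi/\hbar}{e^{2\pi x/\hbar}-1},\qquad \phi_p(x)=c_p\,\zeta(x-x_p).
$$
We look for $\epsilon$-periodic functions with values in $\mathbb C^2$ of the form
$$
m=\binom10-\sum_{h\in\Pi_-}\phi_h\,\bar m(x_h),\qquad \bar m=\binom01-\sum_{p\in\Pi_+}\phi_p\,m(x_p).\tag{4.1}
$$
Evaluating at the points $x_p$ and $x_h$ gives a linear system with determinant
$$
\tau=\det\begin{pmatrix}1&\mathsf A\\ \mathsf B&1\end{pmatrix},\qquad \mathsf A_{ph}=\phi_h(x_p),\qquad \mathsf B_{hp}=\phi_p(x_h).
$$

For large $t$ the $c_p$ decrease geometrically, while $\zeta(x_p-x_h)$ grows at most polynomially. After a diagonal conjugation the entries of $\mathsf A$ and $\mathsf B$ are absolutely summable. Hence $\tau$ and its expansion in principal minors converge absolutely and uniformly on $\mathcal A$.

On the convex subset $\mathcal A_0\subset\mathcal A$ where $|\operatorname{Im}a_i|\le\pi-\pi/2N$, the sum of the absolute values of the entries tends to zero as $t\to\infty$. There the system has a unique polynomially bounded solution, and $m,\bar m$ are tame.

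Write $\wedge$ for the determinant of two vectors. The function $m\wedge\bar m$ has no poles, is periodic and bounded, and tends to $1$ at $+\infty$. So it equals $1$. By (3.9) and (4.1), all poles cancel in
$$
\psi=mQ+\bar m\bar Q.
$$
Thus $\psi$ is an entire solution of the Baxter equation, and $\lambda\,\psi\wedge\psi^{[2]}=1$.

We will need the variation formula
$$
\delta\log\tau=-\sum_{p\in\Pi_+}\operatorname*{Res}_{x_p}\,\delta\phi_p\;m'\wedge m+\sum_{h\in\Pi_-}\operatorname*{Res}_{x_h}\,\delta\phi_h\;\bar m'\wedge\bar m.\tag{4.2}
$$
To prove it, first vary only the data $(c_p,x_p)$ with $p\in\Pi_+$. Since $\tau=\det(1-\mathsf{BA})$, the variation is $-\sum_p\operatorname{Res}_{x_p}\delta\phi_p(x)\,n(x,x)$, where
$$
n(x,y)=\sum_{h,h'}\phi_h(x)\,[(1-\mathsf{BA})^{-1}]_{hh'}\,\zeta(x_{h'}-y).
$$
For $y$ off the vertical lines, consider
$$
n_1=\zeta(x-y)\,m(x)\wedge m(y),\qquad n_2=\zeta(x-y)\,\bar m(x)\wedge m(y).
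$$
Comparing poles and values at $+\infty$, Liouville's theorem gives
$$
n_1=-\sum_h\phi_h\,n_2(x_h),\qquad n_2=-\zeta(x-y)-\sum_p\phi_p\,n_1(x_p).
$$
Eliminating $n_2$ shows that $n_1=n$, so $n(x,x)=m'\wedge m$. This gives the first sum in (4.2). Exchanging the roles of $m$ and $\bar m$ reverses the orientation of $\mathbb C^2$ and gives the second.

### 4.2 The sum over partitions

We show that on $\mathcal A\cap\mathcal T$
$$
e^{J_0(a)}\tau=\sum_we^{J_0(a+2\pi\mathrm iw)}\,Z\Big(\frac{2\pi}{\hbar}(a+2\pi\mathrm iw),(-1)^N\tilde z;\mathrm ig_s,-\mathrm ig_s\Big).\tag{4.3}
$$

A nonzero principal minor is labelled by a finite set $\mathcal P$ with equally many elements in $\Pi_+$ and $\Pi_-$. Let $\operatorname{lc}_y$ denote the leading coefficient of an expansion in powers of $\sigma(x-y)$. By (3.10) and Cauchy's determinant, the minor equals
$$
\prod_{p\in\mathcal P}\big(C_i\operatorname{lc}_{x_p}\mathcal S\big)^{e_p}\prod_{\{p,p'\}\subset\mathcal P}\sigma(x_p-x_{p'})^{2e_pe_{p'}}.\tag{4.4}
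$$
For each $i$, the set $\mathcal P$ lists the particles and holes of a Maya diagram, with charge $w_i$ and Young diagram $Y_i$. The charges sum to zero.

We use formal exponentials $\mathsf e(x)$, with $\mathsf e(x)^*=\mathsf e(-x)$, and set
$$
X=\sum_{p\in\mathcal P}e_p\mathsf e(x_p),\qquad V_w=\sum_i\mathsf e(a_i+2\pi\mathrm iw_i),\qquad d=\mathsf e(\mathrm i\pi)-\mathsf e(-\mathrm i\pi).
$$
Let $X_w$ be the value of $X$ for empty diagrams, so that $dX_w=V_w-V_0$. Adding a box moves one particle by one step. Hence
$$
X=X_w+dK,\qquad K=\sum_i\sum_{(k,l)\in Y_i}\mathsf e\big(a_i+2\pi\mathrm i(w_i+l-k)\big).
$$
It follows that
$$
XX^*=X_wX_w^*+(V_0^*K+V_0K^*)-T_Y,\qquad T_Y=V_w^*K+V_wK^*+d^2KK^*.\tag{4.5}
$$
Here $T_Y$ is the tangent character of the instanton moduli space. By [20, Theorem 2.11] its weights are the $\pm\omega_{ij}(s)$, evaluated at $a+2\pi\mathrm iw$ and $\epsilon_1=-\epsilon_2=2\pi\mathrm i$, up to transposing all diagrams.

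The second product in (4.4) assigns a factor $\sigma(x)^2$ to each pair of nonzero weights $\pm x$ of $XX^*$. By (3.6), a term $\mathsf e(y)$ of $K$ multiplies the first product by $\tilde z\prod_j\sigma(y-a_j)^{-2}$, with a vanishing factor omitted. These sines cancel the middle term of (4.5). The minor is therefore its value at $Y=\emptyset$ multiplied by
$$
\tilde z^{|Y|}\prod_{i,j}\prod_{s\in Y_i}\sigma(\omega_{ij}(s))^{-2}.
$$
This is the corresponding term of $Z$ in (4.3), including the sign $(-1)^{N|Y|}$.

For $Y=\emptyset$, the factors of (4.4) fall into four groups.

1. The $C_i$ give $\exp(-\sum w_i\partial_{a_i}\mathcal W)$ by (3.3). Since $\mathcal W$ is periodic, this is the change of $\exp\frac{\mathrm i}{2\pi}(\mathcal E-1)\mathcal W$ under $a\to a+2\pi\mathrm iw$.

2. The exponentials in $\mathcal S$ give $\exp\frac{\mathrm it}\hbar\sum(a_iw_i+\mathrm i\pi w_i^2)$. This is the change coming from the first term of (2.5).

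3. For $i<j$, let $X_i,X_j$ be the corresponding parts of $X_w$. Then
$$
\mathsf e(a_{ij}+2\pi\mathrm i(w_i-w_j))-\mathsf e(a_{ij})=dX_i\,\mathsf e(-a_j)-d\,\mathsf e(a_i)X_j^*-d^2X_iX_j^*.
$$
Apply multiplicatively the map $\mathsf e(x)\mapsto e^{f_\hbar(x)}$. By (3.6) it sends $d\,\mathsf e(x)$ to $S(x)$ and $d^2\mathsf e(x)$ to $\sigma(x)^{-2}$. The right side becomes exactly the product of the factors of (4.4) that involve both $i$ and $j$. The left side becomes the change of $e^{f_\hbar(a_{ij})}$.

4. For $i=j$, let $\gamma_0=\operatorname{lc}_{\mathrm i\pi}S$. By (3.6),
$$
\operatorname{lc}_{\pm2\pi\mathrm i(n+1/2)}S=\gamma_0\prod_{k=1}^n\sigma(2\pi\mathrm ik)^{\mp2}.
$$
These sines cancel the diagonal Cauchy factors and leave $\gamma_0^{w_i}$. The product over $i$ is $1$.

This proves (4.3).

## 5 The spectral determinant

### 5.1 The resolvent

For $a\in\mathcal A_0$, we claim that $\mathrm O^{-1}$ exists and has kernel
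$$
G(x,y)=\frac{\psi(x)\wedge\psi(y)}{\epsilon\,\sigma(x-y)},\qquad G(x,x)=\frac{\psi'\wedge\psi}{2\pi\mathrm i}.\tag{5.1}
$$

Take $h\in\mathcal D$ and let $u(x)=\int_{\mathbb R}G(x,y)h(y)\,dy$. This is holomorphic for $|\operatorname{Im}x|<\hbar$ and continuous up to the boundary. By (3.8),
$$
|u(x)|\le C\exp\Big[-\frac{|\operatorname{Re}x|}{\hbar}\Big(\pi+\frac N2\Big(\frac\hbar2-|\operatorname{Im}x|\Big)\Big)\Big],
$$
so $u\in\mathcal F$.

On the boundary we use $1/\sigma(x\mp\mathrm i0)=\mathrm{p.v.}\,1/\sigma(x)\pm\frac\epsilon2\delta_{\rm Dirac}(x)$. In $\lambda(u^{[2]}+u^{[-2]})+Wu$, the principal values cancel by the Baxter equation. Each delta term contributes $h/2$, because $\lambda\psi\wedge\psi^{[2]}=1$. Pairing with elements of $\mathcal D$ and shifting contours gives $\mathrm Ou=h$ in $\mathcal F^*$.

The operators $\mathrm O_0^{-1/2}e^{(N/2-j)\mathsf x}\mathrm O_0^{-1/2}$ are of trace class. This also follows from Mercer's theorem applied to (5.1) at $a^\circ$, where $\mathrm O=\mathrm O_0$ by section 5.3 and $G(x,x)=O(|x|e^{-N|x|/2})$. Hence $\mathrm O:\mathcal F\to\mathcal F^*$ is Fredholm of index zero. Its range contains $\mathcal D$, so it is invertible, which proves the claim.

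Since $G$ is continuous, traces are integrals over the diagonal:
$$
\delta\log\Xi=\frac1{2\pi\mathrm i}\int_\Gamma\delta W\;\psi'\wedge\psi\,dx.\tag{5.2}
$$
We have moved the contour to a good line $\Gamma$ close to $\mathbb R$.

Write $(m_1,m_2)=(m,\bar m)$ and $(Q_1,Q_2)=(Q,\bar Q)$, and define
$$
\mu_{\alpha\beta}=m_\alpha'\wedge m_\beta,\qquad \nu_{\alpha\beta}=\{\delta Q_\alpha,Q_\beta\},\qquad R=\sum_{\alpha,\beta}\mu_{\alpha\beta}\nu_{\alpha\beta},\qquad \Omega=\delta W\,(Q'\bar Q-\bar Q'Q).
$$
Both $\mu$ and $\nu$ are symmetric, and $\mu$ is $\epsilon$-periodic. Varying the Baxter equation gives
$$
\delta W\,Q_\alpha Q_\beta=\nu_{\alpha\beta}^{[-2]}-\nu_{\alpha\beta}.\tag{5.3}
$$
The integrand of (5.2) is therefore $\Omega+R^{[-2]}-R$. By (3.8) and $\mu=O(e^{-2\pi|x|/\hbar})$, the function $R$ decays at both ends of the strip between $\Gamma-\epsilon$ and $\Gamma$. So its contribution is the sum of its residues in that strip. The strip contains exactly one point $y$ of each set $x_p+\epsilon\mathbb Z$.

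Suppose $p\in\Pi_+$. Write $Q=\hat Q+\phi_p\bar Q$ and $\bar m=\hat m-\phi_pm$, where $\hat Q$ and $\hat m$ are regular on $x_p+\epsilon\mathbb Z$. Let $\hat\mu,\hat\nu$ be built from $(m,\hat m)$ and $(\hat Q,\bar Q)$. Then
$$
\mu_{12}=\hat\mu_{12}-\phi_p\mu_{11},\qquad \mu_{22}=\hat\mu_{22}-2\phi_p\hat\mu_{12}+\phi_p^2\mu_{11}-\phi_p',
$$
$$
\nu_{12}=\hat\nu_{12}+\phi_p\nu_{22},\qquad \nu_{11}=\hat\nu_{11}+2\phi_p\hat\nu_{12}+\phi_p^2\nu_{22}-\delta\phi_p.
$$
Substituting, we find
$$
R=\text{regular}-\delta\phi_p\;m'\wedge m-\phi_p'\,\nu_{22}.
$$
The first singular term is the one in (4.2).

For the second, note that the singular part of $\Omega$ on $x_p+\epsilon\mathbb Z$ is $\phi_p'\,\delta W\bar Q^2$. By (5.3) its residues telescope:
$$
\sum_{k\ge0}\operatorname*{Res}_{y-k\epsilon}\Omega=-\operatorname*{Res}_y\phi_p'\nu_{22}.
$$
No boundary term remains. By (3.1), $\bar Q(y-k\epsilon)$ is $O(C^k\lambda^k)$, and derivatives cost only powers of $k$.

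For $p\in\Pi_-$ the same computation gives $R=\text{regular}+\delta\phi_p\,\bar m'\wedge\bar m+\phi_p'\nu_{11}$. The residue of the last term is $-\sum_{k\ge1}\operatorname{Res}_{y+k\epsilon}\Omega$.

Call a point of $\Lambda$ *misplaced* if it has $r>0$ and lies below $\Gamma$, or has $r<0$ and lies above $\Gamma$. We have proved
$$
\delta\log\Xi=\delta\log\tau+\frac1{2\pi\mathrm i}\int_{\mathcal C}\Omega\,dx,\qquad \int_{\mathcal C}:=\int_\Gamma+\,2\pi\mathrm i\sum_{\rm misplaced}e_p\operatorname{Res}.\tag{5.4}
$$

### 5.2 The WKB grand potential

We now show that the last term of (5.4) is $\delta J_0$. With $\theta=\log(Q/\bar Q)$ we have
$$
\Omega=\delta W\,Q\bar Q\,\theta',\qquad Q\bar Q=\frac{v^+\bar v^-}P,\qquad \theta'=-\frac t\epsilon+\big(\log g^+g^-+\ell^+-\bar\ell^-\big)'.
$$

Regard the explicit $t$ as independent of $z$. Then $\Omega$ is holomorphic in $z$ near zero. Its residue at a misplaced point $x_p+n\epsilon$ is $O(z^{|n|})$, and is bounded by $2^{-|n|}$ times a power of $|n|$. For given $n$ there are $O(|n|)$ such points. So $\int_{\mathcal C}\Omega$ can be computed order by order in $z$.

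At each order only finitely many poles are misplaced, and $\mathcal C$ is an ordinary contour separating $r>0$ from $r<0$. Shifts by $\epsilon/2$ preserve the sign of $r$, so they produce only boundary terms at infinity.

Using $\lambda Q^-\bar Q^+=1+U$ and $\lambda Q^+\bar Q^-=U$ in (5.3), we obtain
$$
\delta W\,Q\bar Q=\delta\log P+\beta^--\beta^+,\qquad \beta=(1+U)\,\delta\ell-U\big(\delta\ell^{[2]}-\delta\log P^+\big),
$$
$$
(\theta^+-\theta^-)'=\frac{U'}{U(1+U)}.
$$

**Order zero.** Here $\mathcal C=\mathbb R$. We use the Fourier transforms
$$
\int\delta\log P\,e^{\mathrm ikx}dx=-\frac{\mathrm i\pi}{\sinh\pi k}\sum_i\delta a_i\,e^{\mathrm ika_i},\qquad (\log S)'=-\frac{\mathrm i}2\,\mathrm{p.v.}\!\int\frac{\coth(\hbar k/2)}{\sinh\pi k}e^{\mathrm ikx}dk.
$$
Together with (2.6), they give
$$
\frac1{2\pi\mathrm i}\int\delta\log P\,\Big(-\frac t\epsilon+(\log g^+g^-)'\Big)dx=\frac t{2\pi\hbar}\sum_ia_i\delta a_i+\sum_{i,j}\delta a_i\,f_\hbar'(a_{ij}).
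$$
Since $f_\hbar'$ is odd, this is the variation of the first two terms of (2.5).

**Higher orders.** As $x\to\pm\infty$ we have $\beta\to\pm\delta\ell_\infty$ and $\theta'\sim-(t\pm Nx)/\epsilon$. Cut the integral off at $\pm x_*$ and shift the two terms by $\mp\epsilon/2$. The end segments contribute $2(t+Nx_*)\delta\ell_\infty$, and therefore
$$
\int_{\mathcal C}(\beta^--\beta^+)\theta'\,dx=2t\,\delta\ell_\infty+\int_{\mathcal C}\Big[\frac{\beta\,U'}{U(1+U)}+N\delta\ell_\infty\Big]dx.
$$
To this we add
$$
\int_{\mathcal C}\delta\log P\,(\ell^+-\bar\ell^-)'\,dx=\int_{\mathcal C}\big(\ell'\,\delta\log P^--\bar\ell'\,\delta\log P^+\big)dx.
$$
For a derivation $D$, write $\langle h_1,h_2\rangle_D=\delta h_1\,Dh_2-Dh_1\,\delta h_2$, and set $\chi=\log U_0+\ell^{[2]}$. By (3.2), the combined integrand is
$$
\langle\ell,\chi\rangle_{\partial_x}+N\delta\ell_\infty+\big(\delta\ell\,\bar\ell'^{\,[-2]}-\bar\ell'\,\delta\ell^{[2]}\big).
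$$
The last bracket integrates to zero by a shift. The higher orders of $\int_{\mathcal C}\Omega$ are thus
$$
2t\,\delta\ell_\infty+\int_{\mathcal C}I\,dx,\qquad I=\langle\ell,\chi\rangle_{\partial_x}+N\delta\ell_\infty.\tag{5.5}
$$

The function $I$ is $2\pi\mathrm i$-periodic and decays at $\pm\infty$. Put $y=x-\mathrm i\pi$ and integrate $yI$ around the strip between $\mathcal C$ and $\mathcal C+2\pi\mathrm i$. This gives
$$
\int_{\mathcal C}I\,dx=-\sum_{\Sigma\cup\bar\Sigma}\operatorname{Res}\,\langle\ell,\chi\rangle_{y\partial_y}.
$$

We may replace $y\partial_y$ here by $\hat E=E+y\partial_y$. The reason is that $\langle\ell,\chi\rangle_E$ is periodic and vanishes at $\pm\infty$, so its residues sum to zero. The points of $\Sigma\cup\bar\Sigma$ are homogeneous of degree one in $(a,\epsilon)$ in the coordinate $y$. Hence $\hat E$ commutes with shifts by $\epsilon$, and $\hat E\log U_0$ is regular at these points. On the other hand $\delta\log U_0$ has residue $\delta a_i$ at $x_i\pm\epsilon/2$.

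At $\bar\Sigma$ the only singular factor is $\delta\log U_0$. It contributes $-\sum_i\delta a_i\,(\hat E\ell)(x_i+\epsilon/2)$.

At $\Sigma$ we use that $\ell+\bar\ell$ is a function of $\log U=\chi+\bar\ell^{[-2]}$, so their bracket vanishes. Omitting the subscript $\hat E$,
$$
\langle\ell,\chi\rangle=-\langle\ell,\bar\ell^{[-2]}\rangle-\langle\bar\ell,\ell^{[2]}\rangle-\langle\bar\ell,\bar\ell^{[-2]}\rangle-\langle\bar\ell,\log U_0\rangle.
$$
The residue sums of the first two terms cancel by a shift and antisymmetry. The third term is regular on $\Sigma$. The fourth contributes $\sum_i\delta a_i\,(\hat E\bar\ell)(x_i-\epsilon/2)$.

By (3.3), the total is $E\,\delta\mathcal W=\delta(E-1)\mathcal W$. Also $2t\ell_\infty=-t\partial_t\mathcal W$. So (5.5) equals $-\delta(\mathcal E-1)\mathcal W$, and dividing by $2\pi\mathrm i$ gives the variation of the last term of (2.5).

We conclude that $\delta\log\Xi=\delta(\log\tau+J_0)$ in the interior of $\mathcal A_0$. By analytic continuation,
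$$
\Xi=e^{A_N}e^{J_0}\tau\quad\text{on }\mathcal A,\tag{5.6}
$$
for some $A_N$ independent of $a$. Together with (4.3), this is (2.8).

### 5.3 The orbifold point

It remains to evaluate (5.6) at $a^\circ$, where $P=\operatorname{ch}(Nx)$. By uniqueness, the solution of (3.2) is then the one for $N=1$, with $(x,\hbar)$ replaced by $(Nx,N\hbar)$. Hence $W=P$, which means $H=0$ and $\Xi=1$. All the $C_i$ coincide, so $\delta\mathcal W=0$ at this point.

The identity $\sum_je^{\mathrm ika_j^\circ}=\sinh\pi k/\sinh(\pi k/N)$ shows that $\mathcal S$ also reduces to its rank one version. So do the points $x_p$ and the minors (4.4). Thus $\mathcal W$ and $\tau$ are both given by the rank one formula [20]
$$
\log Z_{N=1}=\sum_{n\ge1}\frac{z^n}{n\operatorname{sh}(n\epsilon_1)\operatorname{sh}(n\epsilon_2)}.
$$
Explicitly,
$$
\frac{\mathrm i}{2\pi}(\mathcal E-1)\mathcal W+\log\tau=\frac{\mathcal E-1}{2\pi}\sum_{n\ge1}\frac{e^{-nt}}{2n^2\sin(nN\hbar/2)}+\sum_{n\ge1}\frac{(-1)^n\tilde z^{\,n/N}}{4n\sin^2(ng_s/2N)}.
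$$
Closing the contour upwards shows that this is minus the last term of (2.9). Finally,
$$
\sum_i(a_i^\circ)^2=-\frac{\pi^2(N^2-1)}{3N},\qquad \sum_{i<j}f_\hbar(a_{ij}^\circ)=\frac{f_{N\hbar}(0)-Nf_\hbar(0)}2,
$$
where the second identity follows from (2.6). Substituting in (5.6) gives (2.9) and completes the proof. $\square$

## 6 The matrix model

The theorem gives an exact change of frame for the five dimensional matrix model of [1]. Choose a real $u\in\mathcal T$ with large gaps $u_i-u_{i+1}$, and then take $t$ large. On $\operatorname{Re}a=u$, each ratio $H_je^{-(a_1+\dots+a_j)}$ is close to $1$. The quotient of this plane by the shifts $2\pi\mathrm iw$ is therefore mapped to a cycle homotopic, in $(\mathbb C^*)^{N-1}$, to the standard torus.

Apply Cauchy's formula to (2.1) on this cycle and unfold the sum in (2.8). We obtain
$$
Z_N(M)=\frac1{(2\pi\mathrm i)^{N-1}}\int_{\operatorname{Re}a=u}e^{J(a)}\bigwedge_{j=1}^{N-1}\frac{d\kappa_j(a)}{\kappa_j(a)^{M_j+1}}.\tag{6.1}
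$$
The integral converges absolutely, and it is oriented by the coordinates $a_1+\dots+a_j$. This is the finite $\hbar$ counterpart of the S-duality formula proposed in [1].

The normalization can be compared with the dual four dimensional limit, in which $\tilde z=g_s^{2N}T$ and $g_s\to0$. The first term of (2.9) produces the factor $T^{-(N^2-1)/24N}$ in $e^{A_N}$. The pole of the last term at $k=2\pi\mathrm i/N\hbar$ produces $e^{N^2T^{1/N}}$. This is the $T$-dependence of the prefactor found in [5]. We give the comparison only as a check, since our estimates are not uniform as $\hbar\to\infty$.

## 7 Conclusions

We have proved the TS/ST identity for all $Y^{N,0}$ geometries at Diophantine $\hbar/2\pi$ and large $\xi$, including its normalization and the convergence of the series involved. The NS free energy enters through the solutions of the Baxter equation. The GV free energy and the sum over the root lattice come from cancelling their poles.

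Two problems remain open. The first is to treat rational and Liouville values of $\hbar/2\pi$. At rational values the separate terms of $J$ diverge, and our threshold $t_0$ depends on the Diophantine constants, so one needs estimates that incorporate the cancellation of these divergences. The second is to treat other geometries. Those that engineer $SU(N)$ theories with matter again lead to second order difference equations and are the natural next case.

## A More on the NS limit

We prove (3.3). Take $\epsilon_1,\epsilon_2>0$ and imaginary $a_i$, all generic. The integral representation of (2.3), proved in [21, Theorem 1], becomes after use of Cauchy's determinant
$$
Z=\sum_{k\ge0}\frac1{k!}\int_{[0,2\pi\mathrm i]^k}\prod_{l=1}^k\frac{d\varphi_l}{2\pi\mathrm i}\,U_0(\varphi_l)\ \det_{l,m}\frac1{\operatorname{sh}(\varphi_{lm}+\epsilon_2)}\ \prod_{l,m}\frac{\operatorname{sh}(\varphi_{lm}+\epsilon_1+\epsilon_2)}{\operatorname{sh}(\varphi_{lm}+\epsilon_1)}.
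$$
Here $\varphi_{lm}=\varphi_l-\varphi_m$, and $U_0$ is evaluated at $\epsilon=\epsilon_1+\epsilon_2$.

Expand the determinant in cycles, using $1/\operatorname{sh}\varphi=\sum_{j\ge0}e^{-(j+1/2)\varphi}$. For any $F$ with absolutely convergent Fourier series,
$$
\lim_{\epsilon_2\to0}\epsilon_2\int\prod_{l=1}^n\frac{d\varphi_l}{2\pi\mathrm i}\,\frac{F(\varphi_1,\dots,\varphi_n)}{\prod_{l\bmod n}\operatorname{sh}(\varphi_l-\varphi_{l+1}+\epsilon_2)}=\frac1n\int\frac{d\varphi}{2\pi\mathrm i}\,F(\varphi,\dots,\varphi).
$$
This is immediate for Fourier monomials and follows in general by dominated convergence.

In the last product of the integrand, each unordered pair contributes $1+\epsilon_2\mathcal G(\varphi_{lm})+O(\epsilon_2^2)$ in the same Fourier norm, where
$$
\mathcal G(\varphi)=\operatorname{ct}(\epsilon_1+\varphi)+\operatorname{ct}(\epsilon_1-\varphi).
$$

At each order in $z$, the Mayer expansion of $\log Z$ is a finite sum over connected graphs whose vertices are the cycles. A graph is of order $\epsilon_2^{\,\text{edges}-\text{vertices}}$. So the limit $\mathcal W$ exists and is a sum over trees. A cycle of length $n$ has weight $(-1)^{n-1}U_0^n/n^2$, and an edge joining cycles of lengths $n$ and $n'$ has weight $nn'\mathcal G$.

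Varying $U_0$ marks a root. The usual recursion for rooted trees then gives, for any variation $d$ of $U_0$,
$$
d\mathcal W=\int\frac{d\varphi}{2\pi\mathrm i}\,L\;d\log U_0,\qquad L=\sum_{n\ge1}\frac{(-1)^{n-1}}nU_0^ne^{n\,\mathcal G*L}=\log\big(1+U_0e^{\mathcal G*L}\big).
$$

From now on $\epsilon=\epsilon_1$. The set $\Sigma$ lies to the left of the contour and $\bar\Sigma$ to the right. Define
$$
\ell(x)=\int\frac{d\varphi}{2\pi\mathrm i}\operatorname{ct}(x-\varphi)L(\varphi)\quad(\operatorname{Re}x>0),\qquad \bar\ell(x)=\int\frac{d\varphi}{2\pi\mathrm i}\operatorname{ct}(\varphi-x)L(\varphi)\quad(\operatorname{Re}x<0).
$$
By induction on the order in $z$, these are the sums of the principal parts of $L$ on $\Sigma$ and on $\bar\Sigma$, normalized as in section 3.2. Moreover $\mathcal G*L=\ell^{[2]}+\bar\ell^{[-2]}$, so they solve (3.2).

Varying $z$ gives $z\partial_z\mathcal W=2\ell_\infty$. Varying $a$ and using
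$$
\delta\log U_0=\sum_i\delta a_i\big[\operatorname{ct}(\varphi-x_i+\epsilon/2)-\operatorname{ct}(x_i+\epsilon/2-\varphi)\big]
$$
gives the second identity in (3.3). At each order, both are identities between rational functions of $e^{a_i/2}$ and $e^{\epsilon/2}$. They therefore hold for $\epsilon=\mathrm i\hbar$ and $a\in\mathcal A$, where no denominator vanishes.

## References

[1] G. Bonelli, A. Grassi, A. Tanzini, *New results in $\mathcal N=2$ theories from non-perturbative string*, arXiv:1704.01517.

[2] A. Grassi, Y. Hatsuda, M. Mariño, *Topological strings from quantum mechanics*, arXiv:1410.3382.

[3] S. Codesido, A. Grassi, M. Mariño, *Spectral theory and mirror curves of higher genus*, arXiv:1507.02096.

[4] G. Bonelli, A. Grassi, A. Tanzini, *Seiberg–Witten theory as a Fermi gas*, arXiv:1603.01174.

[5] P. Gavrylenko, A. Grassi, Q. Hao, *Connecting topological strings and spectral theory via non-autonomous Toda equations*, arXiv:2304.11027.

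[6] J. Baerman, A. Grassi, G. Ravazzini, *Higher-rank connections and deformed Schrödinger operators*, arXiv:2605.20338.

[7] R. Kashaev, M. Mariño, *Operators from mirror curves and the quantum dilogarithm*, arXiv:1501.01014.

[8] A. Laptev, L. Schimmer, L. Takhtajan, *Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves*, arXiv:1510.00045.

[9] S. Codesido, J. Gu, M. Mariño, *Operators and higher genus mirror curves*, arXiv:1609.00708.

[10] C. Doran, M. Kerr, S. Sinha Babu, *$K_2$ and quantum curves*, arXiv:2110.08482.

[11] M. Mariño, S. Zakany, *Exact eigenfunctions and the open topological string*, arXiv:1606.05297; M. François, A. Grassi, *On the open TS/ST correspondence*, arXiv:2503.21762.

[12] N. Nekrasov, S. Shatashvili, *Quantization of integrable systems and four dimensional gauge theories*, arXiv:0908.4052.

[13] K. Kozlowski, J. Teschner, *TBA for the Toda chain*, arXiv:1006.2906.

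[14] O. Babelon, K. Kozlowski, V. Pasquier, *Solution of Baxter equation for the $q$-Toda and Toda$_2$ chains by NLIE*, arXiv:1804.01749.

[15] A. Borodin, *Riemann–Hilbert problem and the discrete Bessel kernel*, arXiv:math/9912093.

[16] P. Gavrylenko, O. Lisovyy, *Fredholm determinant and Nekrasov sum representations of isomonodromic tau functions*, arXiv:1608.00958; *Pure $SU(2)$ gauge theory partition function and generalized Bessel kernel*, arXiv:1705.01869.

[17] L. Faddeev, L. Takhtajan, *On the spectral theory of one functional-difference operator from conformal field theory*, arXiv:1408.0307.

[18] C. Meneghelli, G. Yang, *Mayer-cluster expansion of instanton partition functions and thermodynamic Bethe ansatz*, arXiv:1312.4537; J.-E. Bourgine, *Notes on Mayer expansions and matrix models*, arXiv:1310.3566.

[19] M. Aganagic, M. Cheng, R. Dijkgraaf, D. Krefl, C. Vafa, *Quantum geometry of refined topological strings*, arXiv:1105.0630.

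[20] H. Nakajima, K. Yoshioka, *Instanton counting on blowup I*, arXiv:math/0306198.

[21] G. Felder, M. Müller-Lennert, *Analyticity of Nekrasov partition functions*, arXiv:1709.05232.
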